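# Nearly-Linear Time Algorithms for Market Equilibria via Directed Laplacians

Claude

*Autonomous unpublished manuscript*

## Abstract

We give faster algorithms for computing equilibria of Arrow–Debreu exchange markets with CES utilities in the gross substitutes range. This class includes linear and Cobb–Douglas utilities, and we allow arbitrary endowments. For a market with $n$ agents and goods, described by $m$ nonzero numbers, we compute an $\epsilon$-equilibrium in time $\tilde O(m+n\sqrt m)$, where $\tilde O$ hides factors polylogarithmic in $m/\epsilon$. This is nearly linear for dense markets and $\tilde O(n^{3/2})$ for sparse ones. For linear utilities, the best previous bound we know of is $O(n^4\log(1/\epsilon))$.

A second algorithm runs in time $\tilde O(m\min\{\sigma,1/\epsilon\})$, where $\sigma$ is the largest elasticity of substitution. It is nearly linear at every density when the elasticity is bounded or the accuracy is constant. Neither bound depends on the magnitudes of the input numbers.

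The stationary distribution of a Markov chain is the equilibrium of a Cobb–Douglas market. We show that directed Laplacian solvers, developed for that linear case, suffice for the whole nonlinear class.

## 1 Introduction

Undirected Laplacian solvers owe much of their influence to the nonlinear problems whose Newton steps they implement, above all network flows [DS08, BLN+20, BLL+21]. Cohen, Kelner, Peebles, Peng, Sidford and Vladu [CKP+16] began a parallel theory for directed Laplacians, hoping for a primitive of similar reach. Such systems can now be solved in nearly-linear time [CKP+17, CKK+18]. We use them to obtain nearly-linear time algorithms for one of the classical nonlinear problems of computation: finding a general economic equilibrium [AD54].

In an exchange market, each agent sells her endowment and spends the proceeds on the bundle she likes best. An equilibrium is a price vector at which the resulting demands can be met. If every agent divides her income in fixed proportions, money performs a random walk and the equilibrium is its stationary distribution [Eav85]. In general the transition probabilities react to the prices. With linear utilities, all money goes to the goods with the best ratio of utility to price.

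When budgets are fixed in advance, a linear market is a convex flow problem [Shm09], to which the almost-linear time method of [CKL+22] applies. We know of no such reduction for exchange markets. Earlier algorithms for them are of three kinds.

- **Convex programming.** Linear markets have convex formulations [Jai07, DGV16], and the ellipsoid method handles gross substitutes [CPV05]. The fastest bound we know of is Ye's $O(n^4\log(1/\epsilon))$, for linear markets with one good per agent [Ye08].
- **Auctions.** These depend polynomially on $1/\epsilon$ [GK06]. For linear markets, [GO12] takes $\tilde O(mn/\epsilon)$ time.
- **Ascending prices.** These reach high accuracy for gross substitutes [BGH19], and exact equilibria for linear markets [DM15, GV19], in polynomial time of high degree.

Definitions of approximate equilibrium vary slightly among these papers. Ours is Definition 1. We prove the following.

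- **Arbitrary elasticities.** An $\epsilon$-equilibrium can be computed in time $\tilde O(m+n\sqrt m)$. For $m=\Theta(n^2)$ this is optimal up to logarithmic factors. (See Section 4.)
- **Bounded elasticities.** If all elasticities are at most $\sigma$, time $\tilde O(m\sigma)$ suffices. (See Section 3.)
- **A nearly-linear time approximation scheme.** For all elasticities, including linear utilities, time $\tilde O(m/\epsilon)$ suffices. (See Section 3.)

Some restriction on the utilities is needed, since CES markets with strong complementarities are PPAD-hard [CPY17].

We do not obtain nearly-linear time when the market is sparse, the elasticity is unbounded and the accuracy is high all at once. We also do not compute exact equilibria. Like [CKK+18], we count operations on real numbers, and we include $\exp$ and $\ln$ among these operations.

### 1.1 Approach

We apply Newton's method directly to the equations stating that money is conserved. Every flow of money leaves one node and enters another, so the Jacobian has zero column sums. Every flow is homogeneous of degree one in the prices, so the row sums of the Jacobian equal the current imbalances. Near an equilibrium, the Jacobian is therefore nearly an Eulerian Laplacian. We add a small tax and subsidy, which play the role of the restart probability in [CKP+16].

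#### 1.1.1 Bounded elasticity

Here the flows are smooth under relative price changes of size $1/\sigma$. A damped Newton step stays within this range by the maximum principle. We work in phases, and freeze a price once it has doubled during a phase. Comparison with an exact solution shows that polylogarithmically many phases suffice. The box-constrained Newton method of [CMTV17] is a symmetric precedent.

#### 1.1.2 Unbounded elasticity

We smooth the flow on each edge so that it behaves like the flow induced by a logarithmic barrier. The smoothing violates homogeneity slightly, and a subsidy proportional to the degree of each node absorbs the violation. We can then lower the tax and raise the subsidy in $\tilde O(\sqrt m)$ Newton steps.

#### 1.1.3 Steps in sublinear time

To take a step in $\tilde O(n)$ time, we keep a table of approximate flows and update a random sample of it. Sampled steps come from [CLS19], and sampling through expander decompositions comes from [BLN+20], which obtained $\tilde O(n\sqrt m)$ time for bipartite matching. We sparsify the Jacobian by sampling and patching, as in [CKP+17].

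Two further ingredients are needed. Our flows depend on price levels as well as price ratios, so we rescale each expander by a common factor and sample only the deviations from it. We also damp each table entry's error at a rate proportional to a bound on the edge's movement. This keeps every entry accurate without having to search for the inaccurate ones.

### 1.2 Paper Organization

- **Section 2** defines markets and collects our tools.
- **Section 3** gives the algorithm for bounded elasticity and the approximation scheme.
- **Section 4** gives the algorithm for arbitrary elasticity.

## 2 Preliminaries

### 2.1 Notation

Products, quotients and inequalities of vectors are entrywise. We write $\Sigma z$ for the sum of the entries of $z$, $\vec 1_v$ for a standard basis vector, and $\|z\|_H=\sqrt{z^\top Hz}$. A Z-matrix has nonpositive off-diagonal entries. It is column diagonally dominant (CDD) if its column sums are nonnegative.

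Throughout, $\epsilon\in(0,1/2)$ and $\epsilon_0=\epsilon/10$. The letter $K$ denotes a sufficiently large absolute constant. In estimates, the constants hidden by $O(\cdot)$ do not depend on $K$.

### 2.2 Markets

There is one unit of each good $j$. Agent $i$ owns the amount $\omega_{ij}\ge0$ of it, where $\sum_i\omega_{ij}=1$. She has coefficients $a_{ij}\ge 0$ with $\sum_ja_{ij}=1$, a parameter $\theta_i\in[0,1]$, and utility
$$U_i(x)=\Big(\sum_j a_{ij}x_j^{1-\theta_i}\Big)^{1/(1-\theta_i)}\ \ (\theta_i<1),\qquad U_i(x)=\prod_jx_j^{a_{ij}}\ \ (\theta_i=1).$$
Her elasticity is $1/\theta_i$. Linear utilities have $\theta_i=0$ and Cobb–Douglas utilities have $\theta_i=1$. At prices $p$ her income is $I_i=\sum_j\omega_{ij}p_j$.

**Definition 1.** An *$\epsilon$-equilibrium* consists of positive prices and bundles $x_i\ge0$ such that:

- $\sum_ix_{ij}\le1$ for every good $j$;
- every $x_i$ costs at most $I_i$;
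- every $U_i(x_i)$ is at least $1-\epsilon$ times the largest utility obtainable at cost $I_i$.

Utilities are homogeneous, so each agent then spends at least $(1-\epsilon)I_i$. Hence the unsold goods have at most an $\epsilon$ fraction of the total value.

The *network* of the market has the $n$ agents and goods as its node set $V$. It has $m$ edges, each with parameters $(a_e,\theta_e)$:

- a *purchase edge* $(i,j)$ with parameters $(a_{ij},\theta_i)$ for each $a_{ij}>0$;
- an *income edge* $(j,i)$ with parameters $(\omega_{ij},1)$ for each $\omega_{ij}>0$.

Let $\deg(v)\ge1$ be the number of edges at $v$. An edge is always written $e=(u,v)$. We set $b_e=\vec1_u-\vec1_v$ and $\operatorname{div}y=\sum_ey_eb_e$, which is outflow minus inflow. Each agent also receives an auxiliary price $p_i$, so $p\in\mathbb R^V_{>0}$.

Both algorithms finish by applying the next lemma.

**Lemma 2.** *Let $p>0$ and let $y>0$ be a vector on the purchase edges. Put $B_i=\sum_jy_{ij}$ and*
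$$\lambda_{ij}=\theta_i\ln y_{ij}+(1-\theta_i)\ln p_j-\ln(a_{ij}p_i).$$
*Suppose that for all $i$ and $j$:*

1. $B_i\ge(1-\epsilon_0)I_i$;
2. $\sum_iy_{ij}\le(1+3\epsilon_0)p_j$;
3. $\lambda_{ij}\ge-\epsilon_0$ *and* $\sum_jy_{ij}(1-e^{-\lambda_{ij}})\le2\epsilon_0B_i$.

*Then the bundles $x_{ij}=\frac{(1-\epsilon_0)I_i}{(1+3\epsilon_0)B_i}\cdot\frac{y_{ij}}{p_j}$ form an $\epsilon$-equilibrium with $p$.*

*Proof.* The budgets hold by construction. The supplies hold by conditions 1 and 2.

Fix $i$ and let $\hat x_j=y_{ij}/p_j$. The partial derivatives of $U_i$ at $\hat x$ are proportional to $a_{ij}\hat x_j^{-\theta_i}$. They therefore equal $Cp_je^{-\lambda_{ij}}$ for some $C>0$.

Since $U_i$ is concave and homogeneous of degree one, $U_i(z)\le\nabla U_i(\hat x)^\top z$, with equality at $z=\hat x$. By condition 3, every bundle of cost $B_i$ has utility at most $Ce^{\epsilon_0}B_i$, while $U_i(\hat x)\ge C(1-2\epsilon_0)B_i$. After scaling, $x_i$ attains a fraction
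$$\frac{(1-2\epsilon_0)e^{-\epsilon_0}(1-\epsilon_0)}{1+3\epsilon_0}\ge1-\epsilon$$
of the optimum at income $I_i$. ∎

### 2.3 Directed Laplacians and Other Tools

For nonnegative vectors $y,k$ on the edges and $t$ on the nodes, define
$$J(y,k,t)=\sum_eJ_e+\operatorname{diag}(t),\qquad J_e=b_e\,(y_e\vec1_u+k_eb_e)^\top .$$

**Lemma 3.** *The matrix $J=J(y,k,t)$ is a CDD Z-matrix, $J\vec1=\operatorname{div}y+t$, and*
$$\psi^\top J\psi=\sum_e\Big(k_e+\frac{y_e}2\Big)(\psi_u-\psi_v)^2+\frac12\sum_v(\operatorname{div}y+2t)_v\,\psi_v^2 .$$

*Proof.* Each $J_e$ is a Z-matrix with zero column sums, and $J_e\vec 1=y_eb_e$. The formula follows from $\psi_u(\psi_u-\psi_v)=\frac12(\psi_u-\psi_v)^2+\frac12(\psi_u^2-\psi_v^2)$. ∎

We use three published results.

**Theorem 4** ([CKP+16, Section 7.3], with the Eulerian solver of [CKK+18]). *Let $M$ be an invertible CDD matrix with $N$ nonzeros. Suppose that $1/\zeta$ and the condition numbers of $M$ and of its diagonal are at most $\operatorname{poly}(m/\epsilon)$. Given $b$, we can find $q$ with $\|Mq-b\|_2\le\zeta\|b\|_2$ in time $\tilde O(N)$, with high probability.*

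**Theorem 5** ([BBG+22]). *For some $\phi\ge1/\operatorname{polylog}n$, the following can be maintained for a simple $n$-vertex undirected graph under adaptively chosen edge insertions and deletions: an explicit partition of the edges into subgraphs of conductance at least $\phi$, whose vertex counts sum to $O(n\log n)$. The amortized update time is $\operatorname{polylog}n$, and the guarantee holds with high probability.*

A failure in Theorem 4 can be detected, and the call repeated. In Theorem 5 we may pad with isolated vertices to keep the number of updates polynomial in the number of vertices, which affects only factors hidden by $\tilde O$.

**Theorem 6** (Matrix Bernstein [Tro12, Theorem 1.6]). *Let $X_e$ be independent mean-zero matrices with at most $n$ rows and columns. Suppose that $\|X_e\|\le A$, and that $\sum\mathbb EX_eX_e^\top$ and $\sum\mathbb EX_e^\top X_e$ have norm at most $B$. For $L\ge\ln(2n)$, we have $\|\sum X_e\|=O(\sqrt{BL}+AL)$ with probability at least $1-e^{-L}$.*

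## 3 Markets of Bounded Elasticity

In this section we prove the following.

**Theorem 7.** *With high probability, an $\epsilon$-equilibrium can be computed in time $\tilde O(m\min\{\max_i1/\theta_i,\ 1/\epsilon\})$.*

### 3.1 The Algorithm

Set $\gamma=\epsilon_0$, $P=5n/\gamma$ and $\theta_0=\epsilon_0/\ln(2P)$. Give each edge the elasticity $\sigma_e=1/\max\{\theta_e,\theta_0\}$, and let $\sigma=\max_e\sigma_e$. At prices $p$, edge $e$ carries the flow
$$g_e=(a_ep_u)^{\sigma_e}p_v^{1-\sigma_e}.$$
An income edge $(j,i)$ thus carries $\omega_{ij}p_j$. Let the tax be $t_j=\gamma p_j$ on goods and $t_i=0$ on agents, and define
$$\Phi(p)=\operatorname{div}g+t,\qquad J=J\big(g,\ ((\sigma_e-1)g_e)_e,\ t\big).$$
We look for prices with $\Phi(p)\ge\frac12\vec 1$.

Let $p^0$ equal $1$ on goods and $(\sum_ja_{ij}^{\sigma_i})^{-1/\sigma_i}$ on agent $i$, where $\sigma_i$ is the elasticity of her purchase edges. At $p^0$ every node has outflow $1$. Put $M=\lceil\log_2(2P)\rceil$ and $\eta=1/(K\sigma M)$.

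> **Algorithm 1.** Set $p\leftarrow p^0$ and $c\leftarrow\max\{\vec1,\Phi(p)\}$. The *deficit* is always $\nu=c-\Phi(p)\ge0$.
>
> While $\Sigma\nu>1/2$, run a *round* of $M$ phases.
>
> A *phase* sets $S\leftarrow V$ and $\bar p\leftarrow p$. It then repeats the following step while $\Sigma\nu_S>1/(16n)$.
> 1. Solve $(J+2\operatorname{diag}\nu)_{SS}\,q_S=\eta\nu_S$, and set $q=0$ outside $S$.
> 2. Set $p\leftarrow p(1+q)$, and then $c\leftarrow\max\{c,\Phi(p)\}$.
> 3. Remove from $S$ every $v$ with $p_v\ge2\bar p_v$.

### 3.2 The Analysis

**Lemma 8.**

1. *If $v$ maximizes $p^*_v/p_v$ and the maximum is $\rho$, then $\Phi_v(p^*)\ge\rho\,\Phi_v(p)$.*
2. *If $c>0$, $\Sigma c\le5n$ and $\Phi(p)\le c$, then $\sum_jp_j\le P$, all flows are at most $2P$, and $p\le2Pp^0$.*
3. *For every such $c$ there is a $p^*>0$ with $\Phi(p^*)=c$.*

*Proof.* The map $\Phi$ is homogeneous of degree one, and $\Phi_v$ is nonincreasing in every $p_u$ with $u\ne v$. This gives part 1.

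For part 2, $\gamma\sum_jp_j=\Sigma\Phi(p)\le5n$. Agent $i$ spends at most $I_i+c_i\le2P$. She spends at least $(p_i/p_i^0)^{\sigma_i}P^{1-\sigma_i}$, so $p_i\le2Pp_i^0$.

For part 3, a small multiple $p'$ of $p^0$ satisfies $\Phi(p')\le c$. The set $\{p\ge p':\Phi(p)\le c\}$ is compact by part 2. Let $p^*$ maximize $\Sigma p$ over it. If $\Phi_v(p^*)<c_v$, we could raise $p^*_v$ and remain in the set. ∎

**Lemma 9.** *Consider a phase that starts with total deficit $\Delta\le 5n$. It takes $O(\eta^{-1}\log n)$ steps, lowers no price, and increases $\Sigma c$ by $O(\sigma\eta)\Delta$.*

*Proof.* The matrix in step 1 is a Z-matrix. Its row sums are at least $\Phi_v+2\nu_v\ge1+\nu_v$, so its inverse is nonnegative and $0\le q\le\eta\vec 1$. By Lemma 3,
$$\frac12\sum_e\sigma_eg_e(q_u-q_v)^2\le q^\top(J+2\operatorname{diag}\nu)q=\eta\,\nu^\top q\le\eta^2\,\Sigma\nu_S .$$
The new flow on $e$ is
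$$g_e(1+q_v)\Big(1+\frac{q_u-q_v}{1+q_v}\Big)^{\sigma_e}=g_e+g_eq_u+(\sigma_e-1)g_e(q_u-q_v)+O\big(\sigma_e^2g_e(q_u-q_v)^2\big).$$
Hence $\Phi$ changes by $Jq+E$, where $\|E\|_1=O(\sigma\eta^2)\,\Sigma\nu_S$.

On $S$ we have $(Jq)_v=\nu_v(\eta-2q_v)\le\nu_v$, and outside $S$ we have $(Jq)_v\le0$. So each $c_v$ grows by at most $|E_v|$. For $v\in S$, the new deficit is at most $\nu_v(1-\eta+2q_v)+|E_v|$.

Let $\Psi=\sum_{v\in S}\nu_v(\bar p_v/p_v)^2$, which lies between $\Sigma\nu_S/4$ and $\Sigma\nu_S$. Since $(1-\eta+2q_v)/(1+q_v)^2\le1-\eta/2$, a step multiplies $\Psi$ by at most
$$1-\eta/2+O(\sigma\eta^2)\le1-\eta/4 .$$
This bounds the number of steps. It also shows that $\Sigma\nu_S$, summed over the steps, is $O(\Delta/\eta)$, which bounds the growth of $\Sigma c$. ∎

*Proof of Theorem 7.* Initially $\Sigma\nu\le\Sigma c\le4n$. Consider a round that starts with $c=c^0$ and total deficit $\Delta>1/2$. We show that it increases $\Sigma c$ by at most $\Delta/8$ and ends with total deficit at most $\Delta/2$. By induction, $\Sigma c\le5n$ throughout, and there are $O(\log n)$ rounds.

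We have $\Sigma\nu=\Sigma c-\Sigma t$, and $t$ never decreases. Lemma 9 and the choice of $\eta$ therefore show that $\Sigma c$ grows by at most $\Delta/8$ over the $M$ phases.

Let $p^*$ solve $\Phi(p^*)=c^0-\frac1{8n}\vec1$, and let $\rho=\max_vp_v^*/p_v$. Initially $\rho\le2P$, by Lemma 8.

Suppose that $\rho>1$ at the end of a phase, with the maximum attained at $v$. If $v\in S$, then $\Phi_v(p)\ge c_v^0-\frac1{16n}>\Phi_v(p^*)>0$, contradicting part 1 of Lemma 8. So $p_v$ doubled during the phase, and $\rho$ has fallen by at least half.

After $M$ phases we have $p\ge p^*$, so $\Sigma t\ge\Sigma\Phi(p^*)=\Sigma c^0-1/8$. The total deficit is then at most $\Delta/8+1/8\le\Delta/2$.

There are $\tilde O(\sigma)$ steps in all. Each matrix is CDD, has polynomially bounded entries, and has row sums at least $1$. Theorem 4 thus finds $q$ to any inverse-polynomial accuracy in time $\tilde O(m)$. We round negative entries up to zero. Since $\Sigma\nu_S>1/(16n)$ in every step, these errors can be absorbed in the bounds on $E$ and $\Psi$.

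At the end $\Phi\ge\frac12\vec1$. Apply Lemma 2 with $y=g$. We have $B_i\ge I_i+1/2$ and $\sum_iy_{ij}\le(1+\gamma)p_j$, giving conditions 1 and 2. Moreover,
$$\lambda_{ij}=(1/\sigma_i-\theta_i)\ln(p_j/y_{ij}),\qquad 0\le1/\sigma_i-\theta_i\le\theta_0 .$$
So $\lambda_{ij}\ge-\theta_0\ln 2$. By concavity of the logarithm, $\sum_jy_{ij}\lambda_{ij}\le\theta_0B_i\ln(2P)=\epsilon_0B_i$. Since $1-e^{-\lambda}\le\lambda$, condition 3 holds. ∎

## 4 Markets of Arbitrary Elasticity

In this section we prove our main result.

**Theorem 10.** *With high probability, an $\epsilon$-equilibrium can be computed in time $\tilde O(m+n\sqrt m)$.*

Section 4.1 smooths the flows. Section 4.2 describes one step of the algorithm, and Section 4.3 analyzes it. Section 4.4 supplies the starting point and the rounding.

### 4.1 The Smoothed Network

For an edge $e=(u,v)$ with parameters $(a,\theta)$, and with the convention $0\ln0=0$, define
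$$s=(1-\theta)\ln p_v-\ln(ap_u)-\theta\ln\theta,\qquad g=\begin{cases}1/(\theta+s),&s\ge0,\\ \theta^{-1}e^{-s/\theta},&s<0.\end{cases}$$
We call $p$ *admissible* if $s>0$ on every edge with $\theta=0$. For $s<0$, $g$ is the true flow $(ap_u)^{1/\theta}p_v^{1-1/\theta}$. For $\theta=0$, it is the reciprocal of a slack. Put
$$h=-\frac{dg}{ds}=g\min\{g,1/\theta\},\qquad f=1+g,\qquad w=1+\max\{g,h\},\qquad k=w-f .$$
We call $f$ the *target flow* and $w$ the *weight* of the edge. They satisfy
$$1\le f\le w\le f^2,\qquad\theta w\le f .\tag{1}$$
On an income edge $(j,i)$ we have $w=f$ and $0\le f-\omega_{ij}p_j\le2$.

**Lemma 11.** *Let $p$ be admissible and let $p'=p(1+r)$. Suppose that on every edge*
$$\delta_e:=\sqrt{w_e}\,|r_u-r_v|+|r_u|+|r_v|\le1/100 .$$
*Then $p'$ is admissible, $|\ln(w_e'/w_e)|\le3\delta_e$, and*
$$f_e'-f_e=f_er_u+k_e(r_u-r_v)+O\big(\sqrt{w_e}\,(\delta_e^2+|r_u|+|r_v|)\big).$$

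*Proof.* Follow the path $p(1+xr)$ for $x\in[0,1]$, and let a dot denote $d/dx$. Put
$$r_v(x)=\frac{r_v}{1+xr_v},\qquad \Delta(x)=r_u(x)-r_v(x)=\frac{r_u-r_v}{(1+xr_u)(1+xr_v)} .$$
Then $\dot f=\dot g=h\,(\Delta+\theta r_v(x))$.

We have $h/g\le\sqrt w$, $\theta h/g\le1$ and $|d\ln w|\le2|d\ln g|$. As long as $w(x)\le2w(0)$, it follows that
$$|\dot w|/w\le2\big(\sqrt{w}\,|\Delta|+|r_v(x)|\big)\le3\delta_e .$$
So $w(x)$ never reaches $2w(0)$, and the bound on $w'$ holds. Admissibility follows because $w\ge s^{-2}$ when $\theta=0$.

From the definitions, $0\le w-h\le2$ and $0\le f-\theta h\le2\sqrt w$. Hence
$$\dot f=w\Delta+fr_v(x)+O\big(\sqrt w\,(|r_u|+|r_v|)\big).$$
Integrating the derivative of $f/(1+xr_v)$ gives
$$f'-(1+r_v)f=(1+O(\delta_e))\,w\,(r_u-r_v)+O\big(\sqrt w\,(|r_u|+|r_v|)\big).$$
To finish, note that $fr_v+w(r_u-r_v)=fr_u+k(r_u-r_v)$ and $w|r_u-r_v|\le\sqrt w\,\delta_e$. ∎

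With $\phi$ from Theorem 5, fix the parameters
$$\chi=\frac4{\phi^2},\qquad\alpha=\frac1{K\sqrt\chi},\qquad\eta=\frac{\alpha}{K\sqrt m},\qquad L=K\ln\frac m\epsilon,\qquad\Lambda=(K\chi L)^6 .$$

A *state* consists of admissible prices $p$, a table of flows $y$, a tax rate $\gamma\in(0,1]$ and subsidies $c$. The tax vector is $t=\gamma\tau p$, where $\tau$ is fixed, with $\tau_j\ge1$ on goods and $\tau_i=0$ on agents. Define
$$F=\operatorname{div}y+t-c,\qquad\xi=y-f,\qquad H=\sum_ew_eb_eb_e^\top+\operatorname{diag}(c+t),\qquad J=J(y,k,t).$$
The state is *centered* if
$$c\ge K\deg,\qquad\|F\|_{H^{-1}}\le\alpha,\qquad|\xi_e|\le\alpha\sqrt{w_e}\quad\text{for all }e .$$
In a centered state, $H\succeq I$, and $|y-f|\le\alpha f$ by (1). By Cauchy–Schwarz, every vector $z$ on the edges satisfies
$$\|\operatorname{div}z\|_{H^{-1}}\le\|z/\sqrt w\|_2 .\tag{2}$$

**Lemma 12.** *In a centered state, $\psi^\top J\psi\ge0.45\|\psi\|_H^2$ for all $\psi$. Also $\Sigma t\le2\Sigma c$, and every $f_e$ is $O(\Sigma c/\gamma)$.*

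*Proof.* Lemma 3 gives $\psi^\top J\psi\ge\frac{1-\alpha}2\|\psi\|_H^2+\frac12F^\top\psi^2$. The last term has absolute value at most $\alpha\|\psi\|_H^2$, because $\|\psi^2\|_H\le2\|\psi\|_\infty\|\psi\|_H\le2\|\psi\|_H^2$.

Next, $|\Sigma t-\Sigma c|=|F^\top\vec1|\le\alpha\|\vec 1\|_H\le\alpha(\Sigma c+\Sigma t)$. So $\Sigma t\le2\Sigma c$, and the prices of goods sum to at most $2\Sigma c/\gamma$. This bounds the total flow on income edges.

For an agent, (1) gives $|F_i|\le\alpha\|\vec1_i\|_H\le\alpha(c_i+\sum_{e\ni i}f_e)$. Her target outflow is therefore at most twice the sum of her target inflow and $c_i$. ∎

We will always have $\Sigma c/\gamma\le\operatorname{poly}(m/\epsilon)$. All weights then lie in $[1,\operatorname{poly}(m/\epsilon)]$.

### 4.2 The Algorithm

**Pieces.** Each edge has a nominal weight. To *refresh* an edge is to reset its nominal weight to the largest power of two not exceeding $w_e$. We apply Theorem 5 separately to the purchase edges and to the income edges of each nominal weight, ignoring directions. We call the resulting expanders *pieces*. Their vertex counts sum to $\tilde O(n)$.

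A centered state is *good* if $W/2\le w_e\le4W$ for every edge, where $W$ is the nominal weight of that edge.

Within a piece $G$, let $d_v$ be the degree of $v$, and let $\bar\psi$ be the degree-weighted mean of a vector $\psi$. In a good state, Cheeger's inequality gives
$$W\sum_{v\in G}d_v(\psi_v-\bar\psi)^2\le\chi\sum_{e\in G}w_e(\psi_u-\psi_v)^2 .\tag{3}$$

**Sampling.** Suppose each vertex $v$ of each piece is given a number $\rho_v\ge0$. The routine $\mathrm{Sample}(\rho)$ lets $v$ mark each of its edges in the piece independently with probability $\min\{1,\Lambda(\rho_v+1/d_v)\}$. Let $\pi_e$ be the probability that $e$ is marked by at least one endpoint. Put $R_e=1/\pi_e$ if $e$ is marked, and $R_e=0$ otherwise.

The $R_e$ are independent and have mean $1$. For each edge, either $\pi_e=1$ or
$$\pi_e\ge\tfrac\Lambda2\,(\rho_u+\rho_v+1/d_u+1/d_v).\tag{4}$$

**Sparsifying the Jacobian.** Call $\mathrm{Sample}(0)$. For each piece let $\Gamma=\sum_{e\in G}(1-R_e)y_eb_e$, whose entries sum to zero.

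Repeatedly pair a vertex $u$ that has a positive remaining entry with a vertex $v$ that has a negative one. Cancel the smaller magnitude $x$ from both, and add $x(\vec1_u-\vec1_v)\vec1_u^\top$ to a matrix $T_G$. This takes at most $|V(G)|$ pairings, and it ends with $T_G\vec1=\Gamma$. Set
$$\tilde J=\sum_eR_eJ_e+\sum_GT_G+\operatorname{diag}(t).$$
This is a CDD Z-matrix.

The step below either lowers the tax rate or raises the subsidies. The absolute constant $C_0$ is fixed in Lemma 14.

> **Algorithm 2 (one step).** The input is a good state and a choice $(\eta_1,\eta_2)\in\{(\eta,0),(0,\eta)\}$.
> 1. Build $\tilde J$ and find $q$ with $\|\tilde Jq+F\|_2\le\alpha/K$. Set $r=q+\eta_2\vec1$.
> 2. Set $p'=p(1+r)$, $\gamma'=(1-\eta_1)\gamma$ and $c'=(1+\eta_2)c$.
> 3. In each piece define $\rho_v=\sqrt W\,|r_v-\bar r|+|r_v|$ and $\kappa_e=C_0(\rho_u+\rho_v)$. Call $\mathrm{Sample}(\rho)$ with fresh randomness.
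> 4. Set $y'_e=(1+\bar r)y_e+R_ez_e$, where $z_e=f'_e-f_e-\bar ry_e-\kappa_e\xi_e$.
> 5. Refresh the edges marked in step 3, using the prices $p'$.

The quantities $f_e,f'_e,k_e,\kappa_e,z_e$ are evaluated only on marked edges. The effect of step 4 is
$$y'-y=(f'-f)-\kappa\xi+(R-1)z,\qquad\xi'=(1-\kappa)\xi+(R-1)z .\tag{5}$$

### 4.3 The Analysis

In Lemmas 13–16 the step starts from a good state.

#### 4.3.1 The sparsified Jacobian

**Lemma 13.** *With probability at least $1-\operatorname{poly}(m)e^{-L}$, we have $\|H^{-1/2}(\tilde J-J)H^{-1/2}\|\le1/K$. In that case Theorem 4 applies to $\tilde J$, and $\|q\|_H\le3\alpha$.*

*Proof.* Fix a piece and let $D=\operatorname{diag}(d)$. Write
$$W^{-1}D^{-1/2}J_eD^{-1/2}=\mathbf a_e\mathbf b_e^\top,\qquad \mathbf a_e=D^{-1/2}b_e,\qquad \mathbf b_e=W^{-1}D^{-1/2}(y_e\vec1_u+k_eb_e).$$
We have $y_e,k_e=O(W)$. So when $\pi_e<1$, (4) shows that $\|\mathbf a_e\|^2$ and $\|\mathbf b_e\|^2$ are $O(\pi_e/\Lambda)$. Also, $\sum\mathbf a_e\mathbf a_e^\top$ and $\sum\mathbf b_e\mathbf b_e^\top$ have norm $O(1)$.

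Theorem 6, with $A$ and $B$ both $O(1/\Lambda)$, gives
$$\Big\|\sum_{e\in G}(R_e-1)\mathbf a_e\mathbf b_e^\top\Big\|\le\zeta,\qquad\zeta=O(\sqrt{L/\Lambda}).$$
Its scalar case similarly gives $|\Gamma_v|\le\zeta Wd_v$ for all $v$. The absolute values in row $v$ of $T_G$ sum to at most $2|\Gamma_v|$, and the same holds for column $v$. Hence $\|D^{-1/2}T_GD^{-1/2}\|\le2\zeta W$.

The error $E_G=\sum_{e\in G}(R_e-1)J_e+T_G$ has zero row sums and zero column sums. For any vectors $\psi$ and $\psi'$ we may therefore subtract their means, obtaining
$$|\psi^\top E_G\psi'|\le3\zeta W\,\|\psi-\bar\psi\vec 1\|_D\,\|\psi'-\bar\psi'\vec 1\|_D .$$
Apply (3) and sum over the pieces using Cauchy–Schwarz. The total is at most $3\zeta\chi\|\psi\|_H\|\psi'\|_H$, and $3\zeta\chi\le1/K$.

Lemma 12 now gives $\psi^\top\tilde J\psi\ge0.4\|\psi\|_H^2\ge0.4\|\psi\|_2^2$. The entries of $\tilde J$ and $F$ are polynomially bounded, so Theorem 4 applies. Finally, $0.4\|q\|_H^2\le q^\top\tilde Jq\le(\alpha+\alpha/K)\|q\|_H$. ∎

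From now on we condition on this event and on $q$.

#### 4.3.2 The size of a step

Define $E_e=f_e'-f_e-y_er_u-k_e(r_u-r_v)$, the error of the linear model on edge $e$.

**Lemma 14.** *For a suitable absolute constant $C_0$, the prices $p'$ are admissible, and*
$$\|\kappa\|_2=O(1/K),\qquad\|E/\sqrt w\|_2=O(\alpha/\sqrt K),\qquad 6\delta_e\le\kappa_e,\qquad|z_e|\le\kappa_e\sqrt{w_e}.$$

*Proof.* Since $c\ge K\deg$, we have
$$\Big(\sum_v\deg(v)r_v^2\Big)^{1/2}\le\frac{\|q\|_H}{\sqrt K}+\eta\sqrt{2m}=O\Big(\frac\alpha{\sqrt K}\Big).\tag{6}$$
Also $r_u-r_v=q_u-q_v$. So $\|\delta\|_2=O(\alpha)$, and Lemma 11 applies to every edge. Together with $|\xi_e|\le\alpha\sqrt{w_e}$, that lemma gives
$$|E_e|=O\big(\sqrt{w_e}\,(\delta_e^2+|r_u|+|r_v|)\big).$$
By (6), $\|E/\sqrt w\|_2=O(\alpha^2+\alpha/\sqrt K)$, as claimed.

By (3) and (6), $\sum_G\sum_{v\in G}d_v\rho_v^2=O(\chi\alpha^2)=O(1/K^2)$. This bounds $\|\kappa\|_2$.

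Finally, $\delta_e\le2(\rho_u+\rho_v)$, and
$$f'_e-f_e-\bar ry_e=y_e(r_u-\bar r)+k_e(r_u-r_v)+E_e=O\big(\sqrt{w_e}\,(\rho_u+\rho_v)\big).$$
The constant here does not depend on $C_0$. As $|\kappa_e\xi_e|\le\kappa_e\sqrt{w_e}/2$, a large enough $C_0$ gives the last two claims. ∎

**Lemma 15.** *A step can be implemented in amortized time $\tilde O(n)$, with high probability.*

*Proof.* Each piece stores a scalar, and $y_e$ is kept as this scalar times a stored value. Each piece also stores the divergence of its stored values at each of its vertices. Multiplying all flows in a piece by $1+\bar r$ then takes constant time. So does changing one flow or moving one edge to another piece. We can compute $F$ and every $\Gamma$ in time $\tilde O(n)$, plus the number of marked edges.

We generate marks by drawing geometric gaps in the adjacency arrays. The expected number of marks is at most
$$\Lambda\sum_G\sum_{v\in G}(d_v\rho_v+1)=\tilde O(\sqrt m+n)=\tilde O(n).$$
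Here we used Cauchy–Schwarz, the bound on $\sum d_v\rho_v^2$ above, and $m\le n^2$. A Chernoff bound makes this hold with high probability.

Thus $\tilde J$ has $\tilde O(n)$ nonzeros, and step 5 makes $\tilde O(n)$ updates to the decompositions. Theorems 4 and 5 finish the proof. ∎

#### 4.3.3 The imbalance

**Lemma 16.** *Suppose that $\eta_1=0$ or $\Sigma c=O(Km)$. Then the new state satisfies $\|F'\|_{H'^{-1}}\le\alpha$ with probability at least $1-e^{-L}$.*

*Proof.* We have $t'=t+tr-\eta_1t(1+r)$. By Lemma 3, $J\vec1=F+c$, so $Jr=Jq+\eta_2(F+c)$. The term $\eta_2c$ cancels the growth of the subsidies. Using (5), we obtain
$$F'=(F+\tilde Jq)+(J-\tilde J)q+\eta_2F-\eta_1t(1+r)+\operatorname{div}(E-\kappa\xi)+\operatorname{div}\big((R-1)z\big).$$
We show that each term has $H^{-1}$-norm $O(\alpha/\sqrt K)$.

The first three terms have norm $O(\alpha/K)$, by step 1, Lemma 13 and the choice of $\eta$. The fourth has norm at most $2\eta_1\sqrt{\Sigma t}$. By Lemma 12 and the hypothesis, this is $O(\eta\sqrt{Km})=O(\alpha/\sqrt K)$. The fifth is bounded using (2), Lemma 14 and $\|\kappa\xi/\sqrt w\|_2\le\alpha\|\kappa\|_2$.

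For the last term, let $\ell_e=w_eb_e^\top H^{-1}b_e\le1$. We have
$$(\psi_u-\psi_v)^2\le(1/d_u+1/d_v)\sum_{v'\in G}d_{v'}(\psi_{v'}-\bar\psi)^2,$$
so (3) gives $\ell_e\le4\chi(1/d_u+1/d_v)$. When $\pi_e<1$, (4) then yields
$$\ell_e\le8\chi\pi_e/\Lambda,\qquad\kappa_e\le2C_0\pi_e/\Lambda .\tag{7}$$
The vectors $X_e=(R_e-1)z_eH^{-1/2}b_e$ are independent, have mean zero, and vanish when $\pi_e=1$. By (7) and Lemma 14,
$$\|X_e\|=O(1/\Lambda),\qquad\sum_e\mathbb E\|X_e\|^2\le\sum_{e:\pi_e<1}\frac{\kappa_e^2\ell_e}{\pi_e}=O(\chi/\Lambda).$$
Theorem 6 bounds $\|\sum X_e\|$ by $O(\sqrt{\chi L/\Lambda})$, which is $O(\alpha/\sqrt K)$.

Finally, $H'\succeq H/2$ by Lemmas 11 and 14. So $\|F'\|_{H'^{-1}}=O(\alpha/\sqrt K)\le\alpha$. ∎

#### 4.3.4 The table and the nominal weights

**Lemma 17.** *Run at most $N$ steps, starting from a good state in which $y=f$ and all edges have just been refreshed. Stop early if a state is not good or if the event of Lemma 13 fails. With probability at least $1-O(mN^2e^{-L})$, every state produced satisfies $|\xi_e|\le\alpha\sqrt{w_e}$ and $W/2\le w_e\le4W$ on all edges.*

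*Proof.* Fix an edge, drop its subscript, and let $X=\xi/\sqrt w$. Condition on everything that precedes the sampling in step 3.

By Lemmas 11 and 14, $|\ln(w'/w)|\le\kappa/2$. So (5) gives $X'=\mu X+\zeta$, where $0\le\mu\le1-\kappa/2$ and $\zeta=(R-1)z/\sqrt{w'}$ has mean zero. By (7),
$$|\zeta|\le4C_0/\Lambda,\qquad\mathbb E\zeta^2\le8C_0\kappa/\Lambda .$$
Put $A=\sqrt{\Lambda/(16C_0)}$. Then $|A\zeta|\le1$, and so $\mathbb Ee^{\pm A\zeta}\le1+A^2\mathbb E\zeta^2\le e^{\kappa/2}$.

The function $\ln\cosh$ is convex and vanishes at $0$. With the weighted AM–GM inequality, this gives
$$\mathbb E\cosh(AX')\le e^{\kappa/2}\cosh(AX)^{1-\kappa/2}\le\Big(1-\frac\kappa2\Big)\cosh(AX)+\frac{\kappa e}2\le\cosh(AX)+1 .$$
Hold $X$ fixed once the process stops. Then $\mathbb E\cosh(AX)\le N+1$ at all times. Since $A\alpha\ge L$, Markov's inequality gives $\Pr[|X|>\alpha]\le2(N+1)e^{-L}$.

Next, let $Y$ be the sum of $\kappa$ over the steps since the edge was last refreshed, and let $A'=\Lambda/(2C_0)\ge L$. By (7), either $\pi=1$ or $\pi\ge A'\kappa$. In both cases $(1-\pi)e^{A'\kappa}\le1$, so
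$$\mathbb Ee^{A'Y'}=\pi+(1-\pi)e^{A'\kappa}e^{A'Y}\le e^{A'Y}+1 .$$
Hence $\Pr[Y>1]\le(N+1)e^{-L}$ at all times. If $Y\le1$, the weight has changed by a factor of at most $e^{1/2}<2$ since the last refresh. A union bound over edges and steps completes the proof. ∎

### 4.4 Putting It All Together

**Lemma 18.** *In time $\tilde O(m)$ we can choose $\tau$ and a good state with $\gamma=1$, $y=f$, $\Sigma c=O(Km)$ and $\max_j\tau_j=O(Km)$.*

*Proof.* Give every good the price $1$. Then $f\le2$ on income edges.

For agent $i$, let $x$ be the value of $g$ on her purchase edge with the largest coefficient. This value determines $p_i$, and every $x>0$ arises from an admissible $p_i$. Her other purchase edges have $g_e\le x$. Since $h$ increases with $g$, they also have $0\le dg_e/dx\le1$.

Her target outflow is therefore an increasing, $\deg(i)$-Lipschitz function of $x$. It is at least $x$, and it is at most $2\deg(i)$ when $x=1$. With $O(\log m)$ bisection steps we place it between $(K+2)\deg(i)$ and $(K+3)\deg(i)$.

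Set $y=f$. For agents, set $c_i=(\operatorname{div}f)_i$. For goods, set $c_j=K\deg(j)$ and $\tau_j=c_j-(\operatorname{div}f)_j\ge1$. Then $F=0$, and the stated bounds hold. Finally, refresh all edges and build the decompositions. ∎

**Lemma 19.** *Suppose a centered state has $\gamma\tau\le\epsilon_0\vec 1$ and $c\ge12\epsilon_0^{-3}\deg$. Then we can compute an $\epsilon$-equilibrium in time $\tilde O(m)$.*

*Proof.* By Theorem 4, find $\psi$ with $\|H\psi-F\|_2\le\alpha$. Then $\|\psi\|_H\le2\alpha$. Put $\hat y_e=y_e-w_e(\psi_u-\psi_v)$, so that
$$\operatorname{div}\hat y+t-c=(F-H\psi)+(c+t)\psi .$$
It follows that, entrywise,
$$|\hat y-f|\le\sqrt w/10,\qquad|\operatorname{div}\hat y+t-c|\le(c+t)/10 .$$
Let $\beta=\epsilon_0^{-2}$. We apply Lemma 2 to the vector $y^+=\hat y+\beta$ on the purchase edges.

*Conditions 1 and 2.* On an income edge, $w=f\le\omega_{ij}p_j+2$. So AM–GM gives $|\hat y_e-\omega_{ij}p_j|\le\epsilon_0\omega_{ij}p_j+\beta$. Therefore
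$$B_i\ge(1-\epsilon_0)I_i-\beta\deg(i)+0.9c_i\ge(1-\epsilon_0)I_i+c_i/2,$$
$$\sum_iy^+_{ij}\le(1+\epsilon_0)p_j+\beta\deg(j)+1.1t_j-0.9c_j\le(1+3\epsilon_0)p_j .$$

*Condition 3.* On a purchase edge,
$$\lambda=\lambda^0+\theta\ln(y^+/g),\qquad\lambda^0=s+\theta\ln(\theta g).$$
If $s<0$, then $\lambda^0=0$. If $s\ge0$, then $0\le\lambda^0\le s\le1/g$. We distinguish two cases.

- Suppose $g\le\beta$. By (1), $g\le y^+\le3\beta$. So $\lambda\ge0$ and $y^+(1-e^{-\lambda})\le3\beta$.
- Suppose $g>\beta$. By (1), $\sqrt w/10\le g/5$, $y^+\le3g$, and $\theta\sqrt w/g\le\sqrt{2/g}\le2\epsilon_0$. Hence
$$-\epsilon_0\le-\frac{\theta\sqrt w}{5g}\le\lambda\le\frac1g+\frac{\theta(1+\beta+\sqrt w/10)}g\le\frac{2\beta}g+\epsilon_0 .$$
So $y^+(1-e^{-\lambda})\le6\beta+\epsilon_0y^+$.

In both cases $\lambda\ge-\epsilon_0$. Summing over the purchase edges of $i$ gives at most $6\beta\deg(i)+\epsilon_0B_i$. This is at most $2\epsilon_0B_i$, because $B_i\ge c_i/2\ge6\beta\deg(i)/\epsilon_0$. ∎

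*Proof of Theorem 10.* Start from the state of Lemma 18. Take steps with $(\eta_1,\eta_2)=(\eta,0)$ until $\gamma\tau\le\epsilon_0\vec 1$. During these steps $c$ is fixed, so $\Sigma c=O(Km)$. Then take steps with $(\eta_1,\eta_2)=(0,\eta)$ until $c\ge12\epsilon_0^{-3}\deg$.

The hypothesis of Lemma 16 holds in both stages, and $\Sigma c/\gamma\le\operatorname{poly}(m/\epsilon)$ throughout. The number of steps is $O(\eta^{-1}\log(Km/\epsilon))=\tilde O(\sqrt m)$.

By Lemmas 13, 16 and 17 and a union bound, every state is good with high probability. By Lemma 15, the steps take $\tilde O(n\sqrt m)$ time in total. Lemmas 18 and 19 add $\tilde O(m)$ time, and Lemma 19 returns an $\epsilon$-equilibrium. ∎
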